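\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A quantitative Perron method and the rate of convergence\\ of simple Markov strategies in stochastic games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, in a zero-sum stochastic differential game in $\R^d$ with bounded Lipschitz data, simple Markov strategies over a time grid $\pi$ are optimal up to $C|\pi|^{1/(90d+140)}$. Both players may control the volatility, which may degenerate, and neither convexity nor the Isaacs condition is assumed. We also show that the exponent has to depend on the dimension: it cannot exceed a constant times $1/\log d$. In particular, the rate $1/4$ known for control problems fails for games. The method also gives an algebraic rate for monotone approximation schemes of degenerate Isaacs equations.
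\end{abstract}

\section{Introduction}
The purpose of this paper is to estimate how much a player loses, in a zero-sum stochastic differential game, by looking at the state only on a time grid $\pi$. S\^{\i}rbu \cite{sirbu} proved, by the asymptotic Perron method, that the loss vanishes with the mesh $|\pi|$, locally uniformly (see also \cite{fhh}). That proof rests on viscosity comparison and Dini's theorem, and gives no rate. We prove that the loss is {\bf always algebraic} in $|\pi|$ for Lipschitz data, and that {\bf no exponent works in all dimensions}.

For one player, Krylov \cite{k99} obtained the rate $1/6$, and Jakobsen, Picarelli and Reisinger \cite{jpr} improved it to $1/4$. These results, like the error bounds for numerical schemes in \cite{k00,bj}, mollify a semi-solution, so they need a convex or concave Hamiltonian. Without convexity, algebraic rates for monotone schemes are known for uniformly elliptic or parabolic equations, by the work of Caffarelli and Souganidis \cite{cs}, Krylov \cite{k15} and Turanova \cite{tur}. The exponents there are not explicit and may depend on the ellipticity. Degenerate equations have been treated in dimension one or under special structure \cite{j04,j06,bmz}. We are not aware of any earlier rate, even a logarithmic one, for general degenerate second order Isaacs equations.

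Our proof approximates the value from below by a supremum of smooth sub-solutions with polynomially bounded derivatives. It borrows several ideas. Sup-convolutions were used to build strategies by \'Swi\k{e}ch \cite{swiech}. Testing with paraboloids at a fixed scale, and using translation invariance to show that a solution is nearly quadratic at most points, come from \cite{cs}. Differentiating with respect to an approximation parameter is in the spirit of Evans \cite{evans}, and measuring sets of contact slopes is the idea behind the Alexandrov maximum principle. The new step is Lemma \ref{key}, which replaces elliptic regularity by an average over slopes and translations. In the counterexample, we follow Nadirashvili and Vl\u{a}du\c{t} \cite{nv} in constructing functions first and reading the equation off their Hessians.

\section{Set-up and Main Results}
\noindent{\bf The state system.} As in \cite{sirbu}, let
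\[
dX_t=b(t,X_t,u_t,v_t)\,dt+\sigma(t,X_t,u_t,v_t)\,dW_t,\qquad X_s=x\in\R^d,\quad s\le t\le T.
\]
The actions belong to compact metric spaces $U$ and $V$, and $W$ is a Brownian motion for a filtration satisfying the usual conditions. The player $u$ maximizes $\E[g(X_T)]$ and the player $v$ minimizes it. We write $\mathcal U(s)$ and $\mathcal V(s)$ for the predictable (open-loop) controls.

\medskip
\noindent{\bf Standing assumptions.} The coefficients are jointly continuous and, for some $\Lambda<\infty$,
\begin{enumerate}
\item {\bf (B)} $|b|,|\sigma|,|g|\le\Lambda$;
\item {\bf (L)} $|g(x)-g(x')|\le\Lambda|x-x'|$ and, for $f=b,\sigma$,
\[|f(t,x,u,v)-f(t',x',u,v)|\le\Lambda\big(|t-t'|^{1/2}+|x-x'|\big).\]
\end{enumerate}
Here $|\sigma|$ is the Frobenius norm. These assumptions are stronger than the qualitative ones of \cite{sirbu}. They are the ones used for one player in \cite{jpr}, with $g$ bounded. The lower Isaacs equation is
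\begin{equation}\label{isaacs}
-w_t-H^-(t,x,Dw,D^2w)=0,\qquad w(T,\cdot)=g,
\end{equation}
where $H^-=\sup_u\inf_vL$ and $L(t,x,u,v,p,M)=b\cdot p+\frac12\mathrm{Tr}(\sigma\sigma^TM)$.

\begin{Definition}[\cite{sirbu}]
Let $\pi$ be a grid $s=s_0<\dots<s_m=T$ with mesh $|\pi|$. A simple Markov strategy $\alpha\in\mathcal A^M(s,\pi)$ plays $u_t=\xi_j(X_{s_{j-1}})$ on $(s_{j-1},s_j]$. A simple Markov counter-strategy $\gamma\in\mathcal C^M(s,\pi)$ plays $v_t=\eta_j(X_{s_{j-1}},u_t)$ there. The maps $\xi_j,\eta_j$ are Borel. We set
\[
v^-_\pi(s,x)=\sup_{\alpha\in\mathcal A^M(s,\pi)}\inf_{v\in\mathcal V(s)}\E[g(X_T^{s,x;\alpha,v})],\qquad
v^+_\pi(s,x)=\inf_{\gamma\in\mathcal C^M(s,\pi)}\sup_{u\in\mathcal U(s)}\E[g(X_T^{s,x;u,\gamma})].
\]
\end{Definition}

By the main theorem of \cite{sirbu}, equation \eqref{isaacs} has a unique bounded continuous viscosity solution $V^-$, which is the value of the game of feedback strategies against counter-strategies. Moreover $v_\pi^-\le V^-\le v_\pi^+$, and $v_\pi^\pm\to V^-$ locally uniformly as $|\pi|\to0$. Our first result quantifies this.

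\begin{Theorem}\label{main}
Under the standing assumptions there is $C=C(d,\Lambda,T)$ with the following property. For every $s$ and every grid $\pi$ there are $\hat\alpha\in\mathcal A^M(s,\pi)$ and $\hat\gamma\in\mathcal C^M(s,\pi)$ such that, for all $x\in\R^d$, $u\in\mathcal U(s)$ and $v\in\mathcal V(s)$,
\[
\E[g(X_T^{s,x;u,\hat\gamma})]-C|\pi|^{\frac1{90d+140}}\le V^-(s,x)\le\E[g(X_T^{s,x;\hat\alpha,v})]+C|\pi|^{\frac1{90d+140}}.
\]
In particular, $|v_\pi^\pm-V^-|\le C|\pi|^{1/(90d+140)}$.
\end{Theorem}

In view of \cite{jpr}, one would hope for the exponent $1/4$, or at least for one independent of $d$. This is false.

\begin{Theorem}\label{counter}
There is a universal constant $c_*$ such that, for every $d\ge9$, there is a game in $\R^d$ satisfying the standing assumptions, with $T=1$ and $\Lambda=2$, for which
\[
V^-(0,x_m)-v^-_{\pi_m}(0,x_m)\ge|\pi_m|^{c_*/\log d}
\]
along some uniform grids with $|\pi_m|\to0$ and some points $|x_m|\le1$. The coefficients do not depend on time, $V$ is finite, and $\sigma$ depends only on $v$.
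\end{Theorem}

\section{Proof of the rate: a quantitative Perron method}
We treat both players at once. Let $(H,Y,g_0)$ be either $(H^-,V^-,g)$ or $(\inf_u\sup_vL,-V^-,-g)$. In both cases $|Y|\le\Lambda$, $Y(T,\cdot)=g_0$, and $Y$ is a viscosity sub-solution of $-Y_t-H[Y]=0$, where $H[\phi]=H(t,x,D\phi,D^2\phi)$. Symmetric matrices carry the operator norm. The function $H$ is positively homogeneous in $(p,M)$ and, for some $\Lambda_1=\Lambda_1(\Lambda)$,
\begin{align}
H(t,x,p',M')-H(t,x,p,M)&\le\Lambda_1|p'-p|+\Lambda_1|(M'-M)^+|,\label{H1}\\
|H(t,x,p,M)-H(t',x',p,M)|&\le\Lambda_1(|p|+|M|)\big(|t-t'|^{1/2}+|x-x'|\big),\label{H2}\\
H(t,y,\lambda(y-x),M')-H(t,x,\lambda(y-x),M)&\le\Lambda_1\lambda|x-y|^2.\label{H3}
\end{align}
The last inequality holds whenever $\lambda>0$ and
\begin{equation}\label{matrix}
-3\lambda I\le\begin{pmatrix}M'&0\\0&-M\end{pmatrix}\le3\lambda\begin{pmatrix}I&-I\\-I&I\end{pmatrix}.
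\end{equation}

In this section, constants $C$ depend only on $d,\Lambda,T$, and $\eps>0$ is small in terms of these. We write $\langle z\rangle=(1+|z|^2)^{1/2}$, and $B(x,R)$ for the closed ball. Put
\[
h=\eps^{30d+46},\qquad r=\eps^2\sqrt h,\qquad R=\sqrt h/\eps,\qquad N=\eps^{-15d-19},
\]
so that $NR=\eps^3$ and $NR^3=\eps h$. Fix times $s=t_0<\dots<t_n=T$ with $h_k=t_{k+1}-t_k\in[h,3h]$.

\begin{Proposition}[Quantitative Perron]\label{perron}
There are countable families $\mathcal L_k$ of smooth functions on $[t_k,t_{k+1}]\times\R^d$ such that
\begin{enumerate}
\item every $\varphi\in\mathcal L_k$ satisfies $\varphi_t+H[\varphi]\ge0$ and $|\partial_t^iD^j\varphi|\le C_{ij}h^{-i-j/2}$ for all $i,j\ge0$;
\item the envelopes $\Psi_k=\sup_{\varphi\in\mathcal L_k}\varphi$ satisfy
\[
\Psi_0(s,\cdot)\ge Y(s,\cdot)-C\eps,\qquad\Psi_{k-1}(t_k,\cdot)\le\Psi_k(t_k,\cdot)+C\eps h,\qquad\Psi_{n-1}(T,\cdot)\le g_0+C\eps.
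\]
\end{enumerate}
\end{Proposition}

\noindent{\bf The idea of the proof.} We join two discrete schemes by a one-parameter family. The first scheme is made of smooth sub-solutions, and the second dominates $Y$. The parameter matters only where the numerical solution is far from quadratic. We show that the maximum principle can be applied so as to avoid such points almost always.

\subsection{Truncation and local semi-solutions}
Let $\lambda(t)=\eps^{-1}e^{2\Lambda_1(T-t)}$ and
\[Z(t,x)=\sup_y\big\{Y(t,y)-\tfrac12\lambda(t)|x-y|^2\big\}.\]
Then $Z$ is continuous, $Y\le Z\le\Lambda$, and $Z(T,\cdot)\le g_0+C\eps$. Put $K=3\lambda(0)=C/\eps$. Maximizers satisfy $\lambda|x-y|\le2\sqrt{\Lambda\lambda}\le K$, the function $Z(t,\cdot)$ is $K$-Lipschitz, and $Z(t,x)+K|x|^2/2$ is convex in $x$. Define
\[
H_K(t,x,p,M)=\max_{|p'|,|M'|\le K}\big\{H(t,x,p',M')-\Lambda_1|p'-p|-\Lambda_1|(M'-M)^+|\big\}.
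\]
By \eqref{H1} and \eqref{H2}, we have $H_K\le\min(H,CK)$, $H_K(t,x,0,0)=0$, and
\begin{equation}\label{HK}
|H_K(t,x,p,M)-H_K(t',x',p',M')|\le CK\big(|t-t'|^{1/2}+|x-x'|\big)+\Lambda_1\big(|p-p'|+|M-M'|\big).
\end{equation}

\begin{Lemma}\label{comparison}
Let $\phi$ be smooth on $[t_k,t_{k+1}]\times\R^d$ and tend to $+\infty$ as $|x|\to\infty$, uniformly in $t$. If $\phi_t+H_K[\phi]\le0$, and $Z\le\phi$ at time $t_{k+1}$, then $Z\le\phi$.
\end{Lemma}
Proof: Otherwise, for small $\delta>0$ and $\tilde\phi=\phi+\delta/(t-t_k)$, the function $Z-\tilde\phi$ has a maximum at some $(t,x)$ with $t_k<t<t_{k+1}$. Let $y$ attain $Z(t,x)$. Then $Y(t,y)-\tilde\phi(t,x)-\frac12\lambda(t)|x-y|^2$ is maximal at $(t,y,x)$, so $p=\lambda(y-x)$ equals $D\phi(t,x)$.

The parabolic theorem on sums \cite[Theorem 8.3]{cil} gives $M',M$ satisfying \eqref{matrix} such that $M\le D^2\phi(t,x)$ and $(\tilde\phi_t+\frac12\lambda'|x-y|^2,p,M')$ lies in the closed parabolic superjet of $Y$ at $(t,y)$. Since $|p|,|M|\le K$, inequality \eqref{H3} yields the contradiction
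\[
0\le\tilde\phi_t-\Lambda_1\lambda|x-y|^2+H(t,y,p,M')\le\tilde\phi_t+H(t,x,p,M)\le\tilde\phi_t+H_K[\phi]<0.\quad\diamond
\]

Write $Q_{p,M}(z)=p\cdot z+\frac12Mz\cdot z$. For $y\in\R^d$, $|p|,|M|\le N$ and $t\in[t_k,t_{k+1}]$, set
\begin{align*}
\mathcal B(t,z)&=h^2\exp\big(\langle z/\sqrt h\rangle+C_1(t_{k+1}-t)/h\big),\\
\phi^\pm(t,y+z)&=Q_{p,M}(z)+(t_{k+1}-t)\big(H_K(t_k,y,p,M)\pm\eps\big)\pm\mathcal B(t,z).
\end{align*}

\begin{Lemma}\label{barrier}
For a suitable constant $C_1$ we have $\pm(\phi_t^\pm+H_K[\phi^\pm])\le0$. In addition,
\[
|\phi^\pm(t_k,y)-h_kH_K(t_k,y,p,M)|\le C\eps h,\qquad\pm\phi^\pm(t,y+z)\ge\frac{1+|z|^2}{2h}\quad\text{for }|z|\ge R.
\]
\end{Lemma}
Proof: Since $R/\sqrt h=1/\eps$ and $h$ is a power of $\eps$, we have $\mathcal B\ge(1+|z|^2)/h$ for $|z|\ge R$. Also $\mathcal B(t_k,0)\le Ch^2$. This gives the two displayed bounds. By \eqref{HK},
\[|H_K[\phi^\pm]-H_K(t_k,y,p,M)|\le CN(\sqrt h+|z|)+C\mathcal B/h,\]
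with $C$ independent of $C_1$. The first term is at most $\eps$ for $|z|\le R$, and at most $\mathcal B$ otherwise. As $\mathcal B_t=-C_1\mathcal B/h$, it suffices to take $C_1=C+1$. $\diamond$

\subsection{A family of schemes}
For continuous $f$ and $\theta\ge0$, define
\begin{align*}
\underline S_kf(x)&=\max_{p\in\R^d,\,|M|\le N}\Big\{h_kH_K(t_k,x,p,M)+\min_{|z|\le R}\big(f(x+z)-Q_{p,M}(z)\big)\Big\},\\
\overline S_kf(x)&=\min_{p\in\R^d,\,|M|\le N}\Big\{h_kH_K(t_k,x,p,M)+\max_{|z|\le R}\big(f(x+z)-Q_{p,M}(z)\big)\Big\},\\
S_k^\theta f&=\min\big(\overline S_kf,\ \underline S_kf+\theta h_k\big).
\end{align*}
The extrema are attained because $R\ge2\Lambda_1h_k$. If $f$ is $CK$-Lipschitz, the first expression in braces is at most $f(x)+CKR-R|p|/2$, and it is at least $f(x)-CKR$ at $(p,M)=(0,0)$. Hence an optimal $p$ satisfies $|p|\le CK\le N$, and Lemma \ref{barrier} applies to it. The same holds for $\overline S_k$.

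Each of these operators $S$ has the following properties:
\begin{enumerate}
\item[(S1)] if $f\le f'+c$ on $B(x,R)$, with $c\in\R$, then $Sf(x)\le Sf'(x)+c$;
\item[(S2)] $|S[f(\cdot+a)](x)-Sf(x+a)|\le CKh|a|$;
\item[(S3)] $S(f+\psi)\le Sf+\psi+CR^2(\|D\psi\|_\infty+\|D^2\psi\|_\infty)$.
\end{enumerate}
Property (S2) follows from \eqref{HK}. For (S3), shift $p$ by $D\psi(x)$ and use \eqref{HK} and Taylor's formula.

Let $\kappa(z)=c_dr^{-d}\langle z/r\rangle^{-d-3}$ be normalized to have integral one. It is even and has second moment $Cr^2$. Also $|D^j\kappa|\le C_jr^{-j}\kappa$ and $\kappa(z+a)\le C\langle a/r\rangle^{d+3}\kappa(z)$. Therefore, for Lipschitz $G\ge0$ and $j\le2$,
\begin{equation}\label{harnack}
|D^j(\kappa*G)(y')|\le Cr^{-j}\langle(y'-y)/r\rangle^{d+3}\,(\kappa*G)(y).
\end{equation}
Define
\[w_n^\theta=g_0,\qquad w_k^\theta=S_k^\theta(\kappa*w_{k+1}^\theta).\]
By backward induction, using (S1), (S2) and $\overline S_kf\le\sup f$,
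\begin{equation}\label{basic}
w_k^\theta\le\Lambda,\qquad w_k^\theta\text{ is }CK\text{-Lipschitz},\qquad0\le w_k^{\theta+\delta}-w_k^\theta\le T\delta\quad(\delta\ge0).
\end{equation}

\begin{Lemma}\label{top}
There is $\Theta\le C/\eps$ such that $w_k^\Theta\ge Y(t_k,\cdot)-C\eps$ for all $k$.
\end{Lemma}
Proof: Write $Z_k=Z(t_k,\cdot)$ and fix $y$. Let $(p,M)$ be optimal for $\overline S_kZ_{k+1}(y)$, and let $c=\max_{|z|\le R}(Z_{k+1}(y+z)-Q_{p,M}(z))\ge-\Lambda$. By Lemma \ref{barrier}, $c+\phi^+\ge Z$ at time $t_{k+1}$. Lemma \ref{comparison} then gives
\[\overline S_kZ_{k+1}(y)\ge Z_k(y)-C\eps h.\]

By semi-convexity, $Z_{k+1}(y+z)\ge Z_{k+1}(y)+Q_{p,-KI}(z)$ for some $|p|\le K$ and all $z$. Hence $\underline S_kZ_{k+1}\ge Z_{k+1}-CKh$. Since $H_K\le CK$, Lemma \ref{comparison} applies to $Z_{k+1}(y)+K(\delta+|x-y|^2)^{1/2}+CK(t_{k+1}-t)$. Letting $\delta\to0$ gives $Z_{k+1}\ge Z_k-CKh$.

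Thus $S_k^\Theta Z_{k+1}\ge Z_k-C\eps h$ when $\Theta$ is a large constant multiple of $K$. Finally, $\kappa*Z_{k+1}\ge Z_{k+1}-CKr^2\ge Z_{k+1}-\eps h$, again by semi-convexity. Backward induction gives $w_k^\Theta\ge Z_k-C\eps$. $\diamond$

\subsection{Dependence on the parameter}
The next lemma improves the last bound in \eqref{basic} and is the heart of the proof.

\begin{Lemma}\label{key}
If $\theta\ge\eps$ and $0<\delta\le r^4$, then $w_k^{\theta+\delta}-w_k^\theta\le C\eps^2\delta$ for all $k$.
\end{Lemma}
Proof: Write $w_k=w_k^\theta$, $w_k'=w_k^{\theta+\delta}$ and $\mu=\eps^4$. Fix $x_0\in\R^d$. For $(p,q)\in B(0,\mu)^2$, let
\[
\psi(x)=2\mu\langle x-x_0\rangle-p\cdot(x-x_0),\qquad\Phi_k(x)=\frac{w_k'(x)-w_k(x+\delta q)}\delta-\psi(x),\qquad m_k=\max_x\Phi_k(x).
\]
By \eqref{basic}, $|\Phi_k+\psi|\le C$. So the maximum is attained within distance $C/\mu$ of $x_0$, and $m_k$ is continuous in $(p,q)$. We will bound the average of $m_k-m_{k+1}$ over $(p,q)$.

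\medskip\noindent{\bf 1. One step of the maximum principle.} Fix $k$. Put $\bar w=\kappa*w_{k+1}$, $\bar w'=\kappa*w'_{k+1}$, $\bar\psi=\kappa*\psi$ and $\bar G=\kappa*(m_{k+1}-\Phi_{k+1})\ge0$. Then
\begin{equation}\label{identity}
\bar w'=\bar w(\cdot+\delta q)+\delta\big(\bar\psi+m_{k+1}-\bar G\big).
\end{equation}
Note that $\bar w$ and $\bar w'$ do not depend on $(p,q)$. Also $|\bar\psi-\psi|\le C\mu r^2$ and $|D\bar\psi|+|D^2\bar\psi|\le C\mu$.

Let $x$ maximize $\Phi_k$, and let $x'=x+\delta q$. Apply $S_k^{\theta+\delta}$ to \eqref{identity} at $x$, and use (S1), (S3) and (S2) in this order. Since $\mu R^2+Kh\mu\le C\eps^2h$, we obtain
\begin{equation}\label{step}
m_k-m_{k+1}\le C\eps^2h-\min_{B(x,R)}\bar G+\frac{S_k^{\theta+\delta}\bar w(x')-S_k^\theta\bar w(x')}\delta.
\end{equation}
The last term is at most $h_k$.

Call a point $y'$ \emph{rough} if $|\partial_e^j\bar w(y')|>N$ for some unit vector $e$ and some $j\in\{2,3\}$. Suppose that $B(x,2R)$ contains no rough point. Then $|D^2\bar w(x')|\le N$, and on $B(x',R)$ the function $\bar w$ is within $NR^3/6=\eps h/6$ of its second order Taylor polynomial at $x'$. Using this polynomial in both operators gives $\overline S_k\bar w(x')\le\underline S_k\bar w(x')+\theta h_k$. In this case the last term of \eqref{step} vanishes.

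Consequently $m_k-m_{k+1}\le C\eps^2h$, unless $B(x,2R)$ contains a rough point and $\bar G\le h_k$ somewhere in $B(x,R)$. In that event, by \eqref{harnack}, $\bar G\le Ch$ at a neighboring point of the lattice $r\mathbb Z^d$. Therefore
\begin{equation}\label{step2}
m_k-m_{k+1}\le C\eps^2h+3h\,1_{\mathcal E}(p,q),\qquad\mathcal E=\bigcup_y\mathcal E(y),\qquad\mathcal E(y)=\{(p,q):\bar G(y)\le Ch\}.
\end{equation}
Here $y$ ranges over the points of $r\mathbb Z^d\cap B(x_0,C/\mu)$ that have a rough point within distance $4R$. There are at most $C(\mu r)^{-d}$ of them.

\medskip\noindent{\bf 2. The exceptional set is small.} Fix such a $y$, a rough point $y'\in B(y,4R)$, and the corresponding $e$ and $j$. By \eqref{harnack}, on $\mathcal E(y)$ we have
\[
|D\bar G(y)|\le Ch/r,\qquad|\partial_e^{j-1}\bar G(y')|\le Cr^{-2}(R/r)^{d+3}h=C\eps^{-3d-13}.
\]
By \eqref{identity}, $D\bar G(y)+p$ does not depend on $p$. So for each $q$, the $p$-section of $\mathcal E(y)$ lies in a ball of radius $Ch/r$.

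Next, $\delta\|D^{j+1}\bar w\|_\infty\le C\delta Kr^{-3}\le1$. Hence \eqref{identity} and Taylor's formula give
\[
\big|\partial_e^{j-1}\bar G(y')-\delta^{-1}\partial_e^{j-1}(\bar w-\bar w')(y')-q\cdot D\partial_e^{j-1}\bar w(y')\big|\le C.
\]
The middle term does not depend on $(p,q)$, and $|D\partial_e^{j-1}\bar w(y')|>N$. So on $\mathcal E(y)$ the vector $q$ lies in a fixed slab of width $C\eps^{-3d-13}/N$. By Fubini's theorem,
\[
\frac{|\mathcal E|}{\mu^{2d}}\le\frac C{\mu^{2d}}\,(\mu r)^{-d}\Big(\frac hr\Big)^d\mu^{d-1}\,\frac{\eps^{-3d-13}}N=\frac{C\eps^{-15d-17}}N=C\eps^2.
\]

\medskip\noindent{\bf 3. Summation.} By \eqref{step2}, the average of $m_k-m_{k+1}$ over $B(0,\mu)^2$ is at most $C\eps^2h$. So the average of $m_k-m_n$ is at most $C\eps^2$. We conclude because $m_n\le\Lambda\mu$ and
\[m_k\ge\Phi_k(x_0)\ge\delta^{-1}\big(w'_k(x_0)-w_k(x_0)\big)-CK\mu.\quad\diamond\]

\subsection{Proof of Proposition \ref{perron}}
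Use \eqref{basic} for $\theta\le\eps$ and Lemma \ref{key} for $\theta\ge\eps$. This gives $w_k^\Theta-w_k^0\le T\eps+C\eps^2\Theta\le C\eps$. By Lemma \ref{top}, $w_k^0\ge Y(t_k,\cdot)-C\eps$.

We now remove the kernel. Let $\hat w_k(x)=\sup_y\{w_k^0(y)-\eps^{-3}|x-y|^2\}$. This function is $CK$-Lipschitz, a maximizer satisfies $|x-y|\le C\eps^2$, and
\begin{equation}\label{hat}
-\Lambda-1\le Y(t_k,\cdot)-C\eps\le\hat w_k\le\Lambda,\qquad\hat w_n\le g_0+C\eps.
\end{equation}
For all $x,y,z$ we have $(\kappa*w^0_{k+1})(y+z)\le\hat w_{k+1}(x+z)+\eps^{-3}(|x-y|^2+Cr^2)$. Take for $y$ the maximizer in $\hat w_k(x)$. Then $S_k^0\le\underline S_k$, (S1) and (S2) give
\[\hat w_k(x)\le\underline S_k\hat w_{k+1}(x)+CKh\eps^2+C\eps^{-3}r^2\le\underline S_k\hat w_{k+1}(x)+C\eps h.\]

For $y\in\mathbb Q^d$, let $(p,M)$ be optimal for $\underline S_k\hat w_{k+1}(y)$. Put
\[\phi=\min_{|z|\le R}\big(\hat w_{k+1}(y+z)-Q_{p,M}(z)\big)+\phi^-.\]
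The minimum is at most $\Lambda$. By Lemma \ref{barrier} and $H_K\le H$,
\[\phi_t+H[\phi]\ge0,\qquad\phi(t_{k+1},\cdot)\le\hat w_{k+1},\qquad\phi(t_k,y)\ge\hat w_k(y)-C\eps h.\]
Fix a smooth, convex, non-decreasing $\vartheta$ that is constant on $(-\infty,-\Lambda-3]$ and is the identity on $[-\Lambda-1,\infty)$. Then $\varphi_y=\vartheta(\phi)$ has the same three properties, by homogeneity, \eqref{H1} and \eqref{hat}. Where $\phi\ge-\Lambda-3$, we have $|z|\le R$ and therefore $\mathcal B\le C$. This gives the bounds on $\varphi_y$ and its derivatives.

Let $\mathcal L_k=\{\varphi_y:y\in\mathbb Q^d\}$. Its envelope is continuous, so $\Psi_k(t_k,\cdot)\ge\hat w_k-C\eps h$ everywhere. Also $\Psi_k(t_{k+1},\cdot)\le\hat w_{k+1}$. Together with \eqref{hat}, this proves the proposition. $\diamond$

\subsection{Proof of Theorem \ref{main}}
Define $\eps$ by $|\pi|=\eps^2h^3=\eps^{90d+140}$. Since $g$ is bounded, we may assume that $\eps$ is small. If $T-s<h$, all expected rewards are within $C\sqrt h$ of $g(x)$ and there is nothing to prove. Otherwise, choose the times $t_k$ among the points of $\pi$ and apply Proposition \ref{perron}.

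Let $\tau<\tau'$ be consecutive points of $\pi$ in $[t_k,t_{k+1}]$. For $x\in\R^d$, let $\varphi^x$ be the first element of $\mathcal L_k$ with $\varphi^x(\tau,x)>\Psi_k(\tau,x)-\eps(\tau'-\tau)$. Consider the inequality
\begin{equation}\label{choice}
\varphi^x_t(\tau,x)+L\big(\tau,x,u,v,D\varphi^x(\tau,x),D^2\varphi^x(\tau,x)\big)>-\eps.
\end{equation}
If $H=H^-$, let $\xi(x)$ be the first $u$ in a fixed dense sequence for which \eqref{choice} holds for all $v$. If $H=\inf_u\sup_vL$, let $\eta(x,u)$ be the first $v$ in a fixed dense sequence for which it holds. These maps are Borel, and they define $\hat\alpha$ and $\hat\gamma$ on $(\tau,\tau']$.

For $\varphi\in\mathcal L_k$, fixed $(u,v)$ and $t\in[\tau,\tau']$, the function $\varphi_t+L$ changes by at most $Ch^{-3/2}(|t-\tau|^{1/2}+|x'-x|)$ between $(\tau,x)$ and $(t,x')$. Note that $h^{-3/2}|\pi|^{1/2}=\eps$. Apply It\^o's formula on each of the countably many events $\{\varphi^{X_\tau}=\varphi\}$. For any control of the opponent, this gives
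\[
\E[\Psi_k(\tau',X_{\tau'})]\ge\E[\varphi^{X_\tau}(\tau',X_{\tau'})]\ge\E[\Psi_k(\tau,X_\tau)]-C\eps(\tau'-\tau).
\]
Summing over $\pi$ and using part 2 of Proposition \ref{perron}, we get $\E[g_0(X_T)]\ge Y(s,x)-C\eps$. The two choices of $(H,Y,g_0)$ give the two inequalities. $\diamond$

\section{Proof that the exponent depends on the dimension}
In our example, the action $u$ is an announcement of the current position. Truthful announcements are safe. We arrange that the opponent profits whenever the first coordinate lies outside a very thin slab determined by $u$. A Lipschitz reward can punish only large errors directly. Smaller errors are punished through the Hessians of two functions, which we build one scale at a time. Each scale costs new coordinates, but the second derivatives grow only by a constant factor.

The notation of Section 3 is no longer in force. Let $B$ be a large integer. A number is \emph{tame} if it is bounded by a universal power of $B$. A smooth function is tame if the supremum norms of the function and of its derivatives of each fixed order are tame. The symbols $O(\cdot)$ and $o(1)$ refer to $B\to\infty$.

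\begin{Proposition}[One scale]\label{gadget}
There is a universal $C_0\ge1$ such that the following holds for large $B$. There are tame functions $E,\chi,S$ on $\R^7$ and tame numbers $B_1=B$ and $B_2,\dots,B_7\ge B$, with $\partial_1S=0$ and $|\partial_iE|\le C_0B_i$. Whenever $|\zeta_i|\le B_i$ for all $i$, the function $f=\zeta\cdot DE-\chi$ satisfies at every point at least one of
\begin{enumerate}
\item[\rm(I)] $\partial_{ii}f\ge1+|\partial_{ii}S|$ for some $i\ge2$;
\item[\rm(II)] $|\zeta_1-S|\le C_0$ and $\partial_{11}f\ge-C_0$.
\end{enumerate}
\end{Proposition}

We first prove a version with an extra discrete variable, and then store that variable in three real coordinates.

Let $\|t\|=\mathrm{dist}(t,\mathbb Z)$. Fix a smooth $\beta:\R\to[0,1]$ with $\beta(t+\frac12)=1-\beta(t)$ and $\beta(t)=1$ for $\|t\|\le\frac18$. Put $A=3(1+\|\beta''\|_\infty+\|\beta'''\|_\infty)$. For $0<\tau\le\frac18$, let $k_\tau$ be the mollification at scale $\tau$ of the $1$-periodic function equal to $t(1-t)/2$ on $[0,1]$. Then
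\[
0\le k_\tau\le\tfrac18,\qquad k_\tau''=-1+m_\tau,\qquad m_\tau\ge0,\qquad m_\tau(t)=0\ \text{ for }\|t\|\ge\tau.
\]

\subsection{A finite switching system}
\begin{Lemma}\label{switch}
There are a set $J$ of tame cardinality, numbers $S_j=O(B)$, and tame functions $E_j,\chi_j$ on $\R^4$, $j\in J$, with $E_j=O(B^2)$ and $DE_j=O(B)$, having the following property. Put
\[\Pi_{jj'}=A\big(1+|S_j-S_{j'}|^2+B^2|DE_j-DE_{j'}|^2+B^4|E_j-E_{j'}|^2\big)^{1/2}.\]
For $j\in J$ and $\zeta\in[-B,B]^4$, the function $f_j=\zeta\cdot DE_j-\chi_j$ satisfies at every point at least one of
\begin{enumerate}
\item[\rm(i)] $\partial_{ll}f_j\ge2$ for some $l\in\{2,3,4\}$;
\item[\rm(ii)] $|\zeta_1-S_j|\le C$ and $\partial_{11}f_j\ge-C$, with $C$ universal;
\item[\rm(iii)] $\chi_j-\chi_{j'}\ge\Pi_{jj'}+2$ for some $j'\in J$.
\end{enumerate}
\end{Lemma}
Proof: We write points as $(z,y)$, with $y\in\R$ and $z$ in the torus $\mathbb T=(\R/B\mathbb Z)^3$. On a torus, $|z|$ is the distance to $0$. Fix a smooth function $c$ supported in $|z|\le2$ and equal to $z_1(z_2^2-z_3^2)$ for $|z|\le1$. On the unit torus, fix smooth maps $\mathsf s$ and $\mathsf d$ with $\mathsf s(z)=z$ and $\mathsf d(z)=|z|^2$ for $|z|\le\frac14$, and with $\mathsf d\ge\frac1{16}$ elsewhere. We will choose large universal constants $A_1,A_2,A_3$. In this proof $C$ does not depend on them, while the $O$ and $o$ terms may.

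Let $I$ be a $B^{-4}$-net, of tame cardinality, in $\mathbb T\times\{|\bar e|\le A_1B^2\}\times\{|\bar p|\le A_1B\}$. For $i=(\bar z,\bar e,\bar p)\in I$, set
\begin{gather*}
e_i(z)=\bar e+B\,\bar p\cdot\mathsf s\Big(\frac{z-\bar z}B\Big)+c(z-\bar z),\qquad\Delta_i(z)=B^2\,\mathsf d\Big(\frac{z-\bar z}B\Big),\\
\mathcal N_i=\tfrac12|De_i|^2+\tfrac12B^{-2}e_i^2.
\end{gather*}
Then $|e_i|\le CA_1B^2$ and $|De_i|\le CA_1B$. The set $J$ consists of two copies $i,i^*$ of each element of $I$. We define
\begin{gather*}
E_i=E_{i^*}=\beta(y/B)\,e_i(z),\qquad S_i=S_{i^*}=\bar p_1,\\
\chi_i=\mathcal N_i(z)+A_3\Delta_i(z)+A_2B^2k_{1/8}(y/B),\qquad\chi_{i^*}=A_2B^2\big(1+k_{1/8}(y/B-\tfrac12)\big).
\end{gather*}
If $i'\in I$ is within $B^{-4}$ of $(z,e,p)$, then
\begin{equation}\label{net}
|e_{i'}(z)-e|+|De_{i'}(z)-p|+|S_{i'}-p_1|+\Delta_{i'}(z)=O(B^{-3}).
\end{equation}

We have $|\partial_{yy}(\zeta\cdot DE_j)|\le CA_1$. Take $A_2=CA_1+2$, and then $A_1$ so large that $A_1^2/2\ge2A_2+1$. Then (i) holds with $l=4$ if $j=i$ and $\|y/B\|\ge\frac18$. It also holds if $j=i^*$ and $\|y/B-\frac12\|\ge\frac18$. Four cases remain.

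\medskip\noindent{\bf 1.} $j=i^*$ and $\|y/B-\frac12\|<\frac18$. All the functions $E_{j'}$ vanish near the point. Take $i'$ within $B^{-4}$ of $(z,0,0)$. Then $\Pi_{ji'}=O(B)$ and $\chi_j-\chi_{i'}\ge\frac78A_2B^2-o(1)$, so (iii) holds.

\medskip In the other three cases $j=i$ and $\|y/B\|<\frac18$, so $\beta(y/B)=1$ near the point.

\medskip\noindent{\bf 2.} $|z-\bar z|<1$. Here $De_i=\bar p+Dc$. With $\zeta'=(\zeta_1,\zeta_2,\zeta_3)$ and $l\le3$,
\[
\partial_{ll}f_i=(\zeta'-De_i)\cdot\partial_{ll}Dc-|\partial_lDc|^2-B^{-2}\big((\partial_le_i)^2+e_i\,\partial_{ll}c\big)-2A_3.
\]
Hence $\partial_{11}f_i=O(1)$, $\partial_{22}f_i=2(\zeta_1-S_i)+O(1)$ and $\partial_{33}f_i=-2(\zeta_1-S_i)+O(1)$. So (i) or (ii) holds.

\medskip\noindent{\bf 3.} $|z-\bar z|\ge1$ and $\mathcal N_i(z)\ge A_1^2B^2/2$. Then $\chi_i-\chi_{i^*}\ge B^2$ and $\Pi_{ii^*}=A$, so (iii) holds.

\medskip\noindent{\bf 4.} $|z-\bar z|\ge1$ and $\mathcal N_i(z)<A_1^2B^2/2$. Then there is $i'\in I$ within $B^{-4}$ of $(z,e_i(z),De_i(z))$. We have $\Delta_i(z)\ge1$ and $|De_i(z)-\bar p|\le C\Delta_i(z)$, as one sees by treating $|z-\bar z|\le B/4$ and $|z-\bar z|>B/4$ separately. By \eqref{net}, $\Pi_{ii'}\le C\Delta_i(z)$ and $\chi_i-\chi_{i'}=A_3\Delta_i(z)+o(1)$. So (iii) holds if $A_3$ is large. $\diamond$

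\subsection{Proof of Proposition \ref{gadget}}
We write points as $(\omega,a,a',q)\in\R^4\times\R^3$. The variables $a$ and $a'$ each encode an element of $J$, and $q$ selects which of the two is in use. The parameters $\ell,B_5,M,\tau$ are chosen in this order, with $1/\ell,B_5,M,1/\tau$ tame.

\medskip\noindent{\bf 1. Construction.} Let $J=\{1,\dots,|J|\}$. The \emph{plateau} of $j$ is the set of points at distance less than $\ell/4$ from $j\ell+|J|\ell\mathbb Z$. The \emph{core} of $j$ is defined in the same way with $\ell/8$. Let $(\lambda_j)$ be a tame partition of unity on $\R$ with $\lambda_j=1$ on the plateau of $j$. Write $E^a=\sum_j\lambda_j(a)E_j$, and define $\chi^a$ and $S^a$ likewise. Let $\mathsf b\ge0$ be a tame $\ell$-periodic function that vanishes on the cores and satisfies $\mathsf b''\le-1$ off the plateaus.

Fix a smooth $\vartheta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set $\vartheta_{jj'}=\vartheta(\chi_j-\chi_{j'}-\Pi_{jj'})$ and
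\[
F(\omega,a,a')=2(|J|\ell)^2\sum_{j,j'}\lambda_j(a)\,\vartheta_{jj'}(\omega)\,k_{1/(8|J|)}\Big(\frac{a'-j'\ell}{|J|\ell}\Big).
\]
Choose $\ell$ so small that $0\le F\le\frac12$ and $|\partial_{ii}F|\le\frac12$ for $i\le4$. Put $B_1=\dots=B_4=B$, $B_5=B_6=B+\sup|\partial_aE^a|$ and $B_7=B^2$. Define
\[
E=\beta(q)E^a+(1-\beta(q))E^{a'},\qquad S=\beta(q)S^a+(1-\beta(q))S^{a'}.
\]
Then $\partial_iE=O(B_i)$ and $\partial_1S=0$. Let $\Pi=A(1+|\Xi|^2)^{1/2}$, where
\[
\Xi=\big(S^a-S^{a'},\ BD_\omega(E^a-E^{a'}),\ B^2(E^a-E^{a'}),\ B_5\partial_aE^a,\ B_6\partial_{a'}E^{a'}\big)\in\R^8.
\]
By the choice of $A$, for all admissible $\zeta$,
\begin{equation}\label{price}
|\partial_{qq}(\zeta\cdot DE)|+|\partial_{qq}S|\le\Pi.
\end{equation}

Take $M\ge2+|\partial_{aa}S|+|\partial_{aa}(\zeta\cdot DE-\chi^a-F)|$, uniformly over points and admissible $\zeta$. Let $G=\chi^a+M\mathsf b(a)+F$, and let $G'$ be the same function with $a$ and $a'$ exchanged. Finally, set
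\begin{gather*}
\chi=\mathsf t(q)G+(1-\mathsf t(q))G'+\mathsf r(q)\Pi,\\
\mathsf t(q)=\tfrac12+4k_\tau(q-\tfrac12)-4k_\tau(q),\qquad\mathsf r(q)=k_\tau(q)+k_\tau(q-\tfrac12)-\tfrac18.
\end{gather*}
Then
\begin{equation}\label{flag}
-\partial_{qq}\chi=2\Pi+m_\tau(q)\big[4(G-G')-\Pi\big]+m_\tau(q-\tfrac12)\big[4(G'-G)-\Pi\big].
\end{equation}
For $\|q\|<\tau$ we have $|1-\mathsf t|+|\mathsf r|\le C\tau$. We choose $\tau\le\frac18$ so small that
\begin{equation}\label{close}
|\partial_{ii}(\chi-G)|\le\tfrac12\qquad\text{for }i\le6,\ \|q\|<\tau.
\end{equation}

\medskip\noindent{\bf 2. Verification.} If $\|q\|\ge\tau$ and $\|q-\frac12\|\ge\tau$, then \eqref{price} and \eqref{flag} give (I) in the variable $q$. The construction is invariant under $(a,a',q)\mapsto(a',a,q+\frac12)$, so we may assume $\|q\|<\tau$. If $a$ is in no plateau, then \eqref{close} and the choice of $M$ give (I) in the variable $a$.

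Let $a$ be in the plateau of $j$. Near the point, $E=E_j(\omega)$ and $S=S_j$. Also $|\partial_{ii}(f-f_j)|\le1$ for $i\le4$. So alternative (i) of Lemma \ref{switch} gives (I), and alternative (ii) gives (II).

Under alternative (iii) we have $\sum_{j'}\vartheta_{jj'}(\omega)\ge1$. Suppose first that $a'$ is outside the core of every $j'$ with $\vartheta_{jj'}(\omega)>0$. Then $\partial_{a'a'}F\le-2$, and \eqref{close} gives (I) in the variable $a'$. Otherwise $a'$ is in the core of such a $j'$. Then $\Pi=\Pi_{jj'}$ and $G-G'\ge\chi_j-\chi_{j'}-\frac12\ge\Pi$. By \eqref{flag}, (I) holds in the variable $q$. $\diamond$

\subsection{Iteration over scales}
Fix a universal integer $n_0$ such that $\Gamma=B^{n_0}$ bounds the numbers $B_i$ and the $C^4$ norms of $E,\chi,S$. Fix $n\ge1$. From now on, constants may depend on $n$ but not on $B$. Put $\rho_*=\Gamma^{-7}B^{-n/2}$.

\begin{Lemma}\label{pair}
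There is $c>0$ such that, for large $B$, there are smooth functions $\varphi,\psi,\Sigma$ on $\R^{7^n}$ with the following properties. The functions $\varphi,\psi$ have bounded derivatives of all orders, and
\begin{equation}\label{size}
\|\varphi\|_\infty+\|\psi\|_\infty=o(1),\qquad|\partial_{ii}\varphi|+|\partial_{ii}\psi|\le C\Gamma^5\quad\text{for all }i.
\end{equation}
Whenever $|u-x|\le\Gamma^{-7}$,
\begin{equation}\label{dich}
\max_i\big[\partial_{ii}\varphi(u)-\partial_{ii}\psi(x)\big]\ge c\qquad\text{or}\qquad|x_1-\Sigma(u)|\le\rho_*.
\end{equation}
\end{Lemma}
Proof: We construct triples $(\varphi,\psi,\Sigma)$ in increasing dimensions. Each coordinate $i$ carries a \emph{tolerance} $\rho_i$. At every stage, \eqref{size} holds, \eqref{dich} holds whenever $|u_i-x_i|\le\rho_i$ for all $i$, and
\begin{equation}\label{lip}
|\partial_i\varphi|\le C'\Gamma^8\rho_i\quad\text{for all }i.
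\end{equation}
The constants $c,C,C'$ change from one stage to the next. We start in dimension one, with $\varphi=\psi=0$, $\Sigma(u)=u$, $\rho_1=\rho_*$ and $c=1$.

\medskip\noindent{\bf 1. Enlarging one tolerance.} Let $l$ be a coordinate with $\rho_l\le\Gamma^{-7}$, and let $\mathbf e_l$ be its basis vector. Put
\[\rho=\rho_l/C_0,\qquad\nu=c/(2C_0),\qquad\delta=c'\Gamma^{-4},\qquad r=\rho/\delta,\]
where the constant $c'>0$ satisfies $C_0C'c'^2\le\nu$. Add six coordinates $y$. With $E,\chi,S$ evaluated at $(x_l,y)/r$, define
\begin{align*}
\tilde\varphi(x,y)&=\varphi(x-\rho S\mathbf e_l)+\nu r^2(\delta^{-1}E-\chi),\\
\tilde\psi(x,y)&=\psi(x)+\nu r^2\delta^{-1}E,\\
\tilde\Sigma(x,y)&=\Sigma(x-\rho S\mathbf e_l).
\end{align*}
Give the seven coordinates $(x_l,y)$ the tolerances $\rho B_1,\dots,\rho B_7$, and keep the other tolerances.

The added terms are $O(\rho^2\Gamma^{13})=o(1)$. Their first derivatives are $O(\Gamma^8\rho B_i)$ and their second derivatives are $O(\Gamma^5)$. Now consider $\varphi(x-\rho S\mathbf e_l)$. Since $\partial_1S=0$, its derivatives in the old coordinates are those of $\varphi$ at the shifted point. In the new coordinate with index $i\in\{2,\dots,7\}$, its first derivative is $O(\Gamma^5\rho)$. Its second derivative in that coordinate is at most, in absolute value,
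\begin{equation}\label{shift}
|\partial_l\varphi|\,\rho r^{-2}|\partial_{ii}S|+|\partial_{ll}\varphi|\,\delta^2|\partial_iS|^2\le\nu|\partial_{ii}S|+o(1).
\end{equation}
So \eqref{size} and \eqref{lip} persist.

Let $(u,y')$ and $(x,y)$ be within the new tolerances. Put $\zeta=(u_l-x_l,y'-y)/\rho$, so that $|\zeta_i|\le B_i$. Below, $S$ and $f=\zeta\cdot DE-\chi$ are evaluated at $(u_l,y')/r=(x_l,y)/r+\delta\zeta$. Consider the second derivative of $\tilde\varphi$ at $(u,y')$ minus that of $\tilde\psi$ at $(x,y)$, in the $i$-th of the seven coordinates. By Taylor's formula, the added terms contribute
\[\nu\,\partial_{ii}f+O(\delta\Gamma^3)=\nu\,\partial_{ii}f+o(1).\]

In case (I) of Proposition \ref{gadget}, \eqref{shift} shows that this difference is at least $\nu-o(1)$ in some new coordinate.

In case (II), the point $\hat u=u-\rho S\mathbf e_l$ satisfies $|\hat u_l-x_l|=\rho|\zeta_1-S|\le\rho_l$. So \eqref{dich} holds for $(\hat u,x)$. Its second alternative reads $|x_1-\tilde\Sigma(u,y')|\le\rho_*$. Under its first alternative, the added terms matter only in the coordinate $l$, and they lower the difference there by at most $\nu C_0+o(1)=c/2+o(1)$.

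In all cases the new triple satisfies \eqref{dich}, with $\nu/2$ in place of $c$.

\medskip\noindent{\bf 2. Iteration.} For large $B$, each of the seven new tolerances is at least $\sqrt B\rho_l$. In round $m=1,\dots,n$, apply Step 1 to every coordinate whose tolerance is below $\rho_*B^{m/2}\le\Gamma^{-7}$. After that round, all tolerances are at least $\rho_*B^{m/2}$ and the dimension is at most $7^m$. Step 1 is used at most $7^n$ times, so the final constants depend only on $n$. If necessary, add dummy coordinates to reach dimension $7^n$. $\diamond$

\subsection{Proof of Theorem \ref{counter}}
\noindent{\bf 1. A game for each $B$.} Let $V=\{1,\dots,7^n\}$, and let $U_B\subset\R^{7^n}$ be the closed ball of a large radius $R_B$ centered at $0$. With $W$ one-dimensional, consider $dX_t=\mathbf e_{v_t}dW_t$, $X_0=0$, and the running reward
\[\ell_B(x,u,v)=-\tfrac12\partial_{vv}\varphi(u)-\Gamma^{13}\min\big(|x-u|,\Gamma^{-7}\big).\]

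Suppose that, at the points of a grid $\pi'$, the maximizer plays the projection of $X$ onto $U_B$. Then $\E|X_t-u_t|\le|\pi'|^{1/2}+1/R_B$. Also $\ell_B(x,u,v)\ge-\frac12\partial_{vv}\varphi(x)-C_B|x-u|$, with $C_B$ depending on $B$. Take $R_B$ large and $\pi'$ fine. Then It\^o's formula and \eqref{size} give, for every control $v$,
\begin{equation}\label{good}
\E\int_0^1\ell_B(X_t,u_t,v_t)\,dt\ge-o(1).
\end{equation}

Now let $\pi$ be the uniform grid of mesh $B^{-n}$. Take a smooth concave $\Omega:\R\to\R$ with bounded derivatives such that $|\Omega'|\le2\rho_*\Gamma^6$, and $\Omega''\le-\Gamma^6$ on $[-\rho_*,\rho_*]$. Put $\psi^u(x)=\psi(x)+\Omega(x_1-\Sigma(u))$. We claim that, for all $x$ and $u$,
\begin{equation}\label{min}
\min_v\big[\ell_B(x,u,v)+\tfrac12\partial_{vv}\psi^u(x)\big]\le-c/2.
\end{equation}
If $|x-u|\ge\Gamma^{-7}$, the bracket is at most $C\Gamma^5-\Gamma^6$. Otherwise \eqref{dich} applies. Its first alternative gives \eqref{min} directly. Under the second, the bracket with $v=1$ is at most $C\Gamma^5-\Gamma^6/2$.

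Fix a strategy of the maximizer that changes $u$ only at the points of $\pi$. Let the minimizer choose the first minimizing $v$ in \eqref{min} at each point of a much finer grid containing $\pi$. The resulting process $v$ is an open-loop control. The bracket is Lipschitz in $x$, uniformly in $(u,v)$. So, if this grid is fine enough, on each step $(t,t']$ of $\pi$ we have
\[\E\Big[\int_t^{t'}\ell_B+\psi^u(X_{t'})-\psi^u(X_t)\Big]\le-\frac c4B^{-n}.\]
The term $\Omega$ contributes at most $2\rho_*\Gamma^6B^{-n/2}=2\Gamma^{-1}B^{-n}$ in absolute value. Summing over the $B^n$ steps and using \eqref{size}, we obtain
\begin{equation}\label{bad}
\E\int_0^1\ell_B(X_t,u_t,v_t)\,dt\le-\frac c4+o(1).
\end{equation}

\medskip\noindent{\bf 2. A single game.} Let $B=2^m$ with $m\ge m_0$ large, and write $\Gamma_m$ for the corresponding $\Gamma$. Let $U=\prod_{m\ge m_0}U_{2^m}$, which is a compact metric space. The tents $\lambda_m(x')=(2^{-m-2}-|x'-2^{-m}|)^+$ have disjoint supports. In $\R^{7^n+2}$, consider
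\[
dX_t=\mathbf e_{v_t}dW_t,\qquad dX'_t=0,\qquad dX''_t=\sum_{m\ge m_0}\lambda_m(X_t')\,\Gamma_m^{-13}\,\ell_{2^m}(X_t,u_t^m,v_t)\,dt,
\]
with $g=\max(-1,\min(x'',1))$. The series converges uniformly, and the standing assumptions hold with $\Lambda=2$.

Start from $x_m=(0,2^{-m},0)$, and let $\pi_m$ be the uniform grid of mesh $B^{-n}$. The terminal reward equals $(4B\Gamma^{13})^{-1}\int_0^1\ell_B\,dt$. Since $V^-\ge v^-_{\pi'}$, the bounds \eqref{good} and \eqref{bad} give, for large $m$,
\[
V^-(0,x_m)-v^-_{\pi_m}(0,x_m)\ge\frac c{32B\Gamma^{13}}\ge B^{-13n_0-2}=|\pi_m|^{(13n_0+2)/n}.
\]
Given $d\ge9$, take the largest $n$ with $7^n+2\le d$ and add dummy coordinates. Then $n$ is at least a universal positive multiple of $\log d$. $\diamond$

\section{Final Considerations}
\subsection{The best exponent}
Let $a(d)$ be the supremum of the exponents $a$ such that $\|V^--v_\pi^-\|_\infty=O(|\pi|^a)$ for every game in $\R^d$ satisfying the standing assumptions. For $d\ge9$ we have shown that
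\[\frac1{90d+140}\le a(d)\le\frac{c_*}{\log d}.\]
We did not optimize the constants, and we do not know the true order of $a(d)$ between these bounds. For one player the exponent is at least $1/4$ in every dimension \cite{jpr}, so the decay is caused by the presence of the opponent.

\subsection{Symmetric games}
Under the Isaacs condition $\sup_u\inf_vL=\inf_v\sup_uL$, the second Hamiltonian of Section 3 equals $\sup_v\inf_uL$. The map $\eta$ in the proof of Theorem \ref{main} can then be chosen independent of $u$. Both players therefore have simple Markov strategies over $\pi$ that form a saddle point up to $C|\pi|^{1/(90d+140)}$, uniformly in $x$.

\subsection{Monotone schemes}
Proposition \ref{perron} also gives a rate for time-stepping schemes of the type considered by Barles and Souganidis \cite{bs}. For consecutive points $\tau<\tau'$ of $\pi$, let $\mathcal S_\tau$ be an order-preserving map on bounded functions that commutes with the addition of constants. Assume that, for some $m\ge1$ and $\delta>0$, and all smooth $\varphi$ with bounded derivatives on $[\tau,\tau']\times\R^d$,
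\[
\big|\mathcal S_\tau[\varphi(\tau',\cdot)]-\varphi(\tau,\cdot)-(\tau'-\tau)(\varphi_t+H^-[\varphi])(\tau,\cdot)\big|\le(\tau'-\tau)\,\delta\,\|\varphi\|_{C^m}.
\]
Then the result of applying these maps to $g$, backward along $\pi$, differs from $V^-(s,\cdot)$ by at most
\[C(d,\Lambda,T,m)\,(|\pi|+\delta)^{1/(m(30d+46)+1)},\]
provided that $|\pi|+\delta$ is small (depending also on $T-s$).

To see this, define $\eps$ by $\eps h^m=|\pi|+\delta$ and choose the times $t_k$ in $\pi$. For each $\varphi\in\mathcal L_k$,
\[\mathcal S_\tau[\Psi_k(\tau',\cdot)]\ge\mathcal S_\tau[\varphi(\tau',\cdot)]\ge\varphi(\tau,\cdot)-C\eps(\tau'-\tau).\]
Taking the supremum over $\varphi$ and iterating gives the lower bound. The upper bound follows by applying the same argument to $f\mapsto-\mathcal S_\tau[-f]$ and $-V^-$.

\end{document}
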